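\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{A tight exponential lower bound on the minimum number of triangulations using hull peeling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every set of $n$ points in general position in the plane has at least $(\sqrt{12}-o(1))^n$ triangulations.
The double circle attains the base $\sqrt{12}\approx3.464$, so this proves the asymptotic form of the conjecture of Aichholzer, Hurtado, and Noy that double circles have the fewest triangulations.
The best published bound was $\Omega(2.631^n)$, by Aichholzer et al.~(2016).
\end{abstract}

\section{Introduction}
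A \emph{triangulation} of a finite planar point set is an edge-maximal crossing-free straight-line graph on it.
Let $t(n)$ be the smallest number of triangulations of a set of $n$ points with no three on a line.
For plane graphs and many of their subclasses, the corresponding minimum is attained in convex position~\cite{AHHHKV}.
Triangulations behave differently.
A convex $n$-gon has about $4^n$ of them.
The \emph{double circle}, a convex $(n/2)$-gon with one more point just inside the midpoint of each side, has only $\Theta(12^{n/2}n^{-3/2})$~\cite{SS,BFGK}.
Aichholzer, Hurtado, and Noy~\cite{AHN} conjectured that no set has fewer.
This has been verified for $n\le15$, but the best published general bound is $t(n)=\Omega(2.631^n)$~\cite{AAHPSV}.
If interior points may be left unused, the minimum is a Catalan number, as shown by Kupavskii, Volostnov, and Yarovikov~\cite{KVY}.
The growth rates of the maxima are not known either: the published bounds are $9.08$ and $27.28$ for triangulations~\cite{RW,GSS}, and $42.11$ and $162.23$ for plane graphs~\cite{HPS,GSS}.

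In this paper, we determine the growth rate of the minimum: $t(n)^{1/n}$ tends to $\sqrt{12}$ (Theorem~\ref{thm:main}).
We do not prove the exact form of the conjecture, in which the double circle is a minimizer for each individual~$n$.

Our starting point is the production matrix approach of Huemer, Pilz, and Silveira~\cite{HPS}, which builds on generating trees~\cite{HN} and counts graphs on a structured point set by following a single integer along the boundary.
We use a generating tree for an \emph{arbitrary} point set, in which that integer is the height of a stack.
Its basic move removes a hull vertex, as in placing triangulations~\cite{DRS}.
The order of the moves is fixed by a marker on a monotone chain, as in the sweep of Alvarez and Seidel~\cite{AS}.
Since the production rules now depend on the geometry, a potential function takes the place of the Perron eigenvector.

\paragraph{Outline.}
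Section~\ref{sec:warm} explains the method on the extremal example.
Section~\ref{sec:process} defines the general process.
In Section~\ref{sec:count} we bound the total weight of its runs, and show that different runs essentially give different triangulations.
Section~\ref{sec:bound} deduces the main result.

\section{Warm-up for points in convex position}\label{sec:warm}
Scan the vertices of a lower convex hull from left to right, using a stack.
In each turn, either \emph{push} the next vertex, or \emph{pop} the top vertex and cut off the triangle that it forms with its two neighbors.
Give a pop weight $\alpha$ and a push weight $\beta$, where $\alpha\beta=1/4$.
Since $\alpha+\beta\ge1$, the total weight of all sequences of turns never decreases.
A vertex that has been pushed and popped has contributed the factor $1/4$.
So, as long as the stack stays short, the number of sequences grows by a factor of $4$ per vertex.

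Now place a point $z$ just above the midpoint of an edge $ys$; such a point is called \emph{close} to the edge in~\cite{KVY}.
Removing either $y$ or $s$ exposes $z$ and creates the triangle $ysz$.
To avoid producing a triangulation twice, we require that if $s$ is removed first, then $z$ is pushed at once.
We want every interior point to count $\sqrt{12}$ instead of $4$, so we give its exposure the weight
\[
a=4/\sqrt{12}=2/\sqrt3\enspace.
\]
The two ways of handling the edge then have total weight
\[
a(\alpha+\beta^2)\ge 3a/4=1/a\enspace.
\]
If every hull edge loses this factor, then every hull vertex also counts $4/a=\sqrt{12}$, as in the double circle.

In a general point set, edges created during the process can have close points too.
Our task is to compensate for all of these further losses.
We do so by flipping some edges, deleting some hidden points, and performing some pops late.

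\section{The peeling process}\label{sec:process}
\subsection{Fronts and children}
Let $Q$ be a point set in general position with distinct abscissae.
We write $p<q$ if $p$ is to the left of $q$.
``Below $pq$'' means strictly below the \emph{line} through $p$ and $q$, and likewise for ``above''.

The process removes points from $Q$, but never the leftmost or the rightmost one.
The \emph{front} is the lower hull of the remaining points.
Let $c$ be an inner vertex of the front with neighbors $y<c<x$.
The \emph{geodesic} of $c$ is the convex path from $y$ to $x$ that replaces $ycx$ if $c$ is removed.
Its inner vertices are the \emph{children} of $c$, and $c$ is their \emph{parent}.
A child is a \emph{left} or \emph{right} child according to its position relative to~$c$.
Its \emph{predecessor} is the previous vertex of the geodesic.
The leftmost left child, if there is one, is the \emph{first child}.
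The two ends of the front have no children.

Among the remaining points strictly between $y$ and $s$, let $\omega(y,s)$ be the one seen from $y$ with the smallest slope.
For a front edge $ys$, let $m$ be the number of left children of $s$.
If $m\ge1$, the first child of $s$ is $\omega(y,s)$.
Put $z_1=\omega(y,s)$ and $z_{i+1}=\omega(y,z_i)$.
The \emph{depth} of $ys$ is the largest $\ell\ge0$ such that $z_\ell,\dots,z_1$ are the last $\ell$ children of $y$.
For an inner vertex $y$, the depth is positive if and only if $z_1$ exists and $y$ is the only remaining point below $z_1s$.

\subsection{The moves}
The \emph{stack} is an initial part $s_0,\dots,s_j$ of the front, of \emph{height} $j$; at the start $j=0$.
We call $s_j$ the \emph{top} and $s_{j-1}s_j$ the \emph{top edge}.
The front edges to the right of $s_j$ are the \emph{future edges}.
The first of them is the \emph{current edge}, and its right endpoint is the \emph{current vertex}.
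Fix a large integer $H$.
At height $j$ we use the weights $\alpha=\alpha_j=6^{j/H}/4$ and $\beta=1/(4\alpha)$.
Thus $1/4\le\alpha\le3/2$.

\paragraph{Push.}
This move is allowed if $j<H$, and has weight $\beta$.
The current vertex joins the stack, and the current edge stores its depth as a number $\ell$.
A stack edge is \emph{idle} if $\ell=0$, \emph{waiting} if $\ell\ge1$ and $m=0$, and \emph{blocked} if $\ell\ge1$ and $m\ge1$.
Here $m$ always refers to the present set of remaining points.

\paragraph{Pop.}
This move is allowed if $j>0$, and has weight $\alpha$ times a factor $a$ for each child of the top $c$.
We remove $c$ and join it to all vertices of its geodesic, forming a fan of triangles.
The children become \emph{exposed}.
The edges of the geodesic are the \emph{new} edges, and $c$ is their \emph{apex}.
If the top edge was blocked, then the first child is pushed at once, with weight $\beta$; this push is \emph{forced}.

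\paragraph{Offers.}
Let $c$ be the top.
An \emph{offer} is a triple $y<z<d$ of remaining points to the left of $c$ such that $d$ and $c$ are the only remaining points below $yz$, and one of the following holds.
\begin{itemize}
\item \textbf{Deletion.}
The point $d$ is an unmarked left child of $c$ with predecessor $y$, and lies in the triangle $yzc$.
If $d$ is the first child, we also require $\ell\ge2$ on the top edge.

Accepting has weight $a/4$ and removes $d$, so that $z$ becomes a child.
If $d$ was the first child, we decrease $\ell$ by one; otherwise we \emph{mark}~$y$.
Declining marks $d$.
\item \textbf{Late pop.}
The points $y,d,c$ are the last three vertices of the stack, and $yd$ is waiting and not yet \emph{spent}.

Accepting has weight $\alpha/2$, removes $d$, and adds the triangle $ydc$.
The stack edge $yc$ inherits $\ell$ from $yd$, and is therefore blocked.
It has apex $d$, and it \emph{must} be flipped when $c$ is popped.
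Declining makes $yd$ spent.
\end{itemize}
Declining has weight $1$.
We call $y$ the \emph{anchor} and $yz$ the \emph{line} of the offer.

\paragraph{Vouchers and labels.}
If the top edge has a \emph{voucher}, then a pop can be performed in two ways: with or without flipping that edge.
A \emph{one-shot} voucher can be used only in the first turn after its edge was pushed, while a \emph{lasting} one does not expire.

Vouchers are given to new edges as follows.
A new edge $ys$ with apex $c$ is \emph{plain} if $m=0$.
Otherwise, let $y,z,z^+$ be the first three vertices of the geodesic of $s$.
Call the edge \emph{good} if
\[
\text{the segments $cz$ and $ys$ cross,}\quad\text{and}\quad\text{$z<c$ or $z^+$ is below $cz$.}
\]
A good edge gets a voucher, which is one-shot if $c<z$ and $m=1$, and lasting otherwise.
Its flip is a \emph{left flip} if $c<z$.
All other flips, including those caused by late pops, are \emph{right flips}.
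A good edge is \emph{shared} if $z<c$ and the top edge was waiting when $c$ was popped; otherwise it is \emph{light}.
Flipping a shared edge has weight $1/2$, and every other flip has weight $1$.
An edge that is neither plain nor good is \emph{open} if $s$ is the first child of $c$, and \emph{heavy} otherwise.
There are three exceptions.
\begin{itemize}
\item[(E1)] If the top edge is blocked or is flipped, the first new edge gets no voucher, and is heavy unless it is plain.
\item[(E2)] After a pop with a left flip, suppose that the second new edge ends in a right child and would get a one-shot voucher.
Then it gets none and is heavy.
\item[(E3)] An edge that is pushed with depth $0$ loses its voucher, except if it is light and popping instead would have produced a heavy last new edge.
In that case its voucher becomes one-shot.
\end{itemize}

\paragraph{Runs.}
While there is an offer, we take the first one in some fixed order and accept or decline it.
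When there is none, we \emph{stop} if the current vertex is the rightmost point.
Otherwise we take a \emph{turn}, that is, a push or a pop, and repeat.
A \emph{run} is a sequence of such decisions up to the stop, and its weight is the product of their weights.
After the stop we pop $s_j,\dots,s_1$ and make the flips required by late pops.
These \emph{final pops} involve no weights, pushes, offers or vouchers.

\subsection{Basic properties}
The geodesic of the right endpoint of a future edge does not change before the turn in which that edge is current.
A left child of a stack vertex remains one until it is deleted or exposed, and the number of left children never decreases.
If a stack edge $ys$ stores $\ell\ge1$, then $z_\ell,\dots,z_1$ are consecutive children of $y$; offers preserve this.
A forced push therefore creates an edge of depth $\ell-1$.

A vertex that is popped late has no children, since they would be below the line of the offer.
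It follows that \emph{the anchor of an accepted offer is not removed while $c$ is on the stack}.
Indeed, the anchor is either a marked child, or the left endpoint of a blocked edge, in which case it has a child.

Consequently, the deleted points inside a fan triangle $yzc$, in order of deletion, form a sequence $d_1>\dots>d_k>d_{k+1}=z$ with $d_i$ inside the triangle $yd_{i+1}c$.
We join $d_i$ to $y$, $c$ and $d_{i+1}$.
Then we carry out the flips.
The triangle above a flipped edge $ys$ has the original $\omega(y,s)$ as its third vertex.
The triangle below it is contained in the one spanned with its apex.
Hence their union is convex.
By (E1), no triangle takes part in two flips.
So every run yields a triangulation $T$ of the region between the first and the last front, which uses all points of that region.

\begin{lemma}\label{lem:new}
Let $c$ be popped, with right neighbor $x$.
Let $ys$ be a new edge that is neither plain nor good, and let $z=\omega(y,s)$.
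Then one of the following holds.
\begin{itemize}
\item[(i)] The point $s$ is a left child, it lies in the triangle $yzc$, and $s,c$ were the only points below $yz$.
\item[(ii)] We have $s=x$, and all left children of $x$ were already left children of $x$ before the pop.
\end{itemize}
\end{lemma}
\begin{proof}
The line $ys$ separates $c$ from $z$.
If $z<c$, the segments $cz$ and $ys$ cross unless (i) holds.

Let $c<z$.
If $z^+$ is below $cz$, then $cz$ has larger slope than $yz$.
So the line $cz$ separates $y$ from $s$, and the edge is good.
Hence $z^+$ is above $cz$.
If $s$ were a child, the next vertex $s'$ of the geodesic of $c$ would be below $cs$, and thus below $cz$.
So would $z^+$, which lies on or under the segment $zs'$.
Therefore $s=x$.
As $c$ is above $zz^+$, the geodesic of $x$ from $z$ onwards was the same before the pop.
\end{proof}

\begin{lemma}\label{lem:push}
There is no offer at the moment of a push, forced or not.
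\end{lemma}
\begin{proof}
We use induction on time; only forced pushes need an argument.
Let $z$ be pushed by force onto~$y$.
At the previous push onto $y$, the point $z$ was on the geodesic $\Gamma$ of $y$, and nothing to the left of $z$ has changed since then.
Suppose that there is an offer now.
Then $z$ is above its line, while some earlier vertex of $\Gamma$ is on or below it.
By convexity, all points to the right of $z$ were above this line at the previous push.
So the offer existed already then.
\end{proof}

\begin{lemma}\label{lem:idle}
Let $s$ be popped in a turn with idle top edge $ys$, where $y$ is an inner vertex, and let $z$ be its first child.
Then, in the next turn, some remaining point $p\ne y$ with $p<z$ is below $zs$.
Moreover, an open edge has depth $0$ in its turn.
\end{lemma}
\begin{proof}
Such a point existed when $s$ was pushed, and it is still present just after the pop.
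Suppose that the following offers remove all such points.
Consider the first accepted offer, with line $M$.
Its anchor survives and is therefore above $zs$, while $z$ is above $M$.
Hence $M$ runs below the line $zs$ to the right of $z$.
When $s$ was pushed, all points to the right of $z$ were on or above $zs$, and the points to the left of $z$ were the same as now.
So the offer existed then, contradicting Lemma~\ref{lem:push}.

If $yz$ is open, then $z$ lies in the triangle $yz's$, where $z'=\omega(y,z)$.
Thus $p$ is also below $z'z$, and the depth is $0$.
(For $y=s_0$ the depth is always $0$.)
\end{proof}

\begin{lemma}\label{lem:wait}
Before the stop, a waiting edge becomes blocked only after it is spent.
When a late pop is offered, the top edge is idle and has no voucher.
\end{lemma}
\begin{proof}
Let $ys$ be waiting and $z=\omega(y,s)$.
The edge becomes blocked when the last point $c\neq s$ below $yz$ is removed.
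If $c$ is on the front, it is the right neighbor of $s$.
If $c$ is popped, then the late pop of $s$ has been offered before.
If $c$ is popped late, then $\omega(s,c)$ is a child of $s$ and is also below $yz$, a contradiction.
If $c$ is deleted, then the top edge starts at $s$.
Either $c$ is not the first child, and the first child is under the segment $sc$; or $\ell\ge2$, and $\omega(s,c)$ is under the segment $yc$.
Again $c$ was not the last point.

Now let the late pop of $s$ be offered, with top $c$.
The edge $sc$ is idle because $s$ has no children.
Suppose that it has a voucher.
By (E3), no turn has been taken since $c$ was pushed, and so only non-first children of $c$ have been removed since then.
They were above $yz$, because the first child is.
Thus popping $s$ instead of pushing $c$ would have produced the single new edge $yc$, which is good since $z<s<c$.
This contradicts (E3).
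\end{proof}

\section{Counting runs and triangulations}\label{sec:count}
For a run, let $N$ be the number of removed points, including those of the final pops.
Let $\sigma$ be the number of its late pops plus the number of its flips of shared edges.

\subsection{A potential for runs}
Put $r=1/a$, $h=0.825$ and $\tau=1.027$.
We use the following functions of $\alpha\in[1/4,3/2]$:
\begin{align*}
g&=\min\{1,\ 0.63+0.45\beta,\ a(\beta+\tfrac14),\ 1.89\beta\}, & \kappa&=\min\{1,\ a\beta/g\}, & \chi&=\min\{0.99+\alpha,\ a^3\},\\
\theta&=\min\{1,\ a\beta(1+\alpha/2)\}, & \psi&=\min\{1,\ \tfrac12+\beta\}, & \eta&=1+1/(8+4\alpha).
\end{align*}
They satisfy
\begin{equation}\label{eq:basic}
\kappa\ge0.61,\qquad \theta\le\psi\le2\theta,\qquad g\le\theta+(\psi-\theta)\alpha,\qquad \alpha a+(1-\alpha)g\ge1\ \text{ for }\alpha\le1 .
\end{equation}
For the third inequality, which is trivial if $\theta=1$, use $g\le0.63+0.45\beta$ for $\alpha\le0.515$ and $g\le a(\beta+\frac14)$ otherwise.
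For the fourth, treat each term of the minimum separately.
Here and below, all numerical claims concern explicit functions of one variable.
Many of them follow directly from
\[
A\alpha+B\beta\ge\sqrt{AB}\qquad\text{and}\qquad A\alpha+B\beta^2\ge\tfrac34(A^2B)^{1/3}\enspace.
\]

The \emph{potential} $\Phi$ of a state is the product of the following \emph{values} of its front edges.
For a stack edge $s_{i-1}s_i$ the functions are evaluated at $\alpha_i$, and for the current edge at the present height.

\paragraph{Stack edges.}
The value is
\[
a^{\min(m,3)}\ \text{ if idle},\qquad a\beta\,g^{\ell-1}a^{\min(m-1,3)}\ \text{ if blocked},\qquad w\,g^{\ell-1}\ \text{ if waiting}.
\]
Here $w=g$ until the first turn after the push, $w=\theta$ afterwards, and $w=a\beta$ once the edge is spent.
Each marked left child of the right endpoint contributes a further factor $h$, except that the factor is $\kappa$ for the first child over a blocked edge.
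A voucher on an idle edge contributes $1+0.7\alpha$.
On a blocked edge it contributes $\chi$ if it is one-shot, $3/2$ if the edge is shared, and $2$ otherwise.

\paragraph{Future edges.}
Plain, light and open edges have value $1$, and shared edges have value $\psi$.
A heavy edge has value $h_m$, where $h_1=r$ and $h_m=h$ for $m\ge2$.
We also put $h_0=1$.

Consider an edge $cx$ of the initial front, and let $k$ be the number of right children of $c$.
We regard the edge as plain if $m=0$, as heavy if $m\ge1$ and $k\le1$, and as \emph{rich} otherwise.
A rich edge with $m=1$ has value $0.91$.
For a rich edge with $m\ge2$, let $y,p$ be the last two children of $c$, and let $p',z$ be the first two children of $x$.
The edge is \emph{favorable} if $k\ge3$, or if $k=m=2$ and either $p\ne p'$ or $y$ is below $zx$.
Its value is $0.875$ if it is favorable, and $0.858$ otherwise.

One case needs finer accounting.
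Suppose that a favorable edge $cx$ is current, that $c$ still has exactly two right children $y,p$, that the depth is $2$, and that $c$ is popped.
Then $px$ is heavy with $m=1$.
The edge $yp$ is plain: otherwise it would be good by Lemma~\ref{lem:new}, and $\omega(y,p)$ would be below $cy$, contrary to $y=\omega(c,p)$.
We call $yp$ \emph{primed} and give it the value $\tau$.
If the primed edge is pushed, then $px$ becomes \emph{boosted}.
Its value is then $\eta r$ while the stack edge ending in $y$ is waiting and not spent, and $9r/8$ otherwise.
If $y$ is popped late, $px$ reverts to being heavy.
A boosted edge has depth~$0$, because $y$ is below $zx$.

\begin{lemma}\label{lem:start}
If the initial front has $f$ edges, then the initial potential is at least $r^f$ for $Q$ or for its mirror image in a vertical line.
\end{lemma}
\begin{proof}
Reflection exchanges $k$ and $m$.
It suffices to show that the two values of each edge have product at least $r^2=3/4$.
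We have $0.91\cdot0.825=0.875\cdot0.858>3/4$.
So it remains to see that an edge with $k=m=2$ and $p=p'$ is favorable in one of the two orientations.
Otherwise $y$ is above $zx$ and $z$ is above $cy$.
Then the path $cyzx$ has increasing slopes, although $y$ and $z$ are above $cx$.
\end{proof}

\begin{lemma}\label{lem:step}
At every decision, the sum over all outcomes of the weight times the new potential is at least $(1-O(1/H))\Phi$, with an absolute implied constant.
For deletion offers it is at least $\Phi$.
\end{lemma}
\begin{proof}
We prove the inequality without loss, pretending that all functions involved are evaluated at the same~$\alpha$.
For a turn at height $0<j<H$ we choose $\alpha=\alpha_{j+1}$.
The pretense then affects only boundedly many positive Lipschitz factors, because the powers of $g$ in existing stack edges are either carried over at the same position or bounded by $1$.
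Stack edges that are not mentioned below can only gain left children.
By Lemma~\ref{lem:wait}, this does not decrease their values.

\medskip\noindent\emph{Offers.}
For the deletion of a first child we need $\kappa+a/(4g)\ge1$, which holds as $g\le a(\beta+\frac14)$.
For another deletion we need $h+\frac a4\min(h,\kappa)\ge1$, which follows from~\eqref{eq:basic}.

In a late pop, the top edge is idle and has no voucher.
The top keeps all its left children and gains a new first child.
So it suffices that $a\beta+\frac\alpha2a\beta\ge\theta$.
If the current edge is boosted, we use $\frac98+\frac\alpha2=\eta(1+\frac\alpha2)$ as well.

\medskip\noindent\emph{Turns: the current edge.}
Let the current edge have value $V$, depth $\ell$ and parameter $m$.
Let the top have $k\ge\ell$ right children.
Let $B$ be the value of the current edge after a push, multiplied by $\eta$ if it is primed.
Let $A$ be $a^k$, multiplied by the value of the last new edge of a pop if that edge is heavy, and by $\tau$ if the pop creates a primed edge.
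If $\ell\ge1$, the pop exposes the first child of the current vertex, if there is one.
So Lemma~\ref{lem:new} gives
\[
A\ge a^kh_m\ \text{ always},\qquad A\ge a^kh_{m-1}\ \text{ if }\ell,m\ge1 .
\]

\medskip\noindent\emph{Turns: the top edge.}
We compare all other factors arising in a pop with the value of the top edge.
Each left child contributes $a$.
By Lemma~\ref{lem:new}, a heavy new edge ending in a non-first left child ends in a marked one, since there is no offer.
So it has been paid for.
If the top edge is blocked and stores~$\ell'$, the forced push contributes $\beta$ and an edge of value at least $g^{\ell'-1}$, unless this edge is blocked.
In that case the first child was marked, and the value is at least $\kappa g^{\ell'-1}$.

A flip gives a second copy of these factors, with weight $1$ or $1/2$.
In this copy, (E1) costs at most a factor $h$, and only for an idle top edge.
Rule (E2) costs at most a factor $r$, and only for a one-shot voucher with $k\ge1$.
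Note that $1+hr>1.7$.
Finally, if the top edge is waiting, then it is not spent, and the pop creates at most one shared edge.

Hence it suffices to prove
\begin{equation}\label{eq:goal}
\xi_1\alpha A+\xi_0\beta B\ge\xi V
\end{equation}
for the following triples.
\begin{center}
\begin{tabular}{l|ccc}
top edge & $\xi$ & $\xi_0$ & $\xi_1$\\\hline
waiting, first turn after its push & $g$ & $\theta$ & $\psi$\\
idle with a voucher & $1+0.7\alpha$ & $1$ & $1.7$\\
blocked with a one-shot voucher, $k=0$ & $\chi$ & $1$ & $2$\\
blocked with a one-shot voucher, $k\ge1$ & $\chi$ & $1$ & $1+r$\\
all other cases & $1$ & $1$ & $1$
\end{tabular}
\end{center}
At height $0$ there is no top edge, $\beta=1$ and $B\ge V$, so the push alone suffices.
At height $H$ we have $\alpha=3/2$ and $A\ge hV$, so the pop alone suffices.
In general, by~\eqref{eq:basic} and linear interpolation, \eqref{eq:goal} follows from
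\begin{align}
\alpha A+\beta B&\ge V,\tag{I}\\
2\alpha A+\beta B&\ge(1+\alpha)V,\tag{II}\\
(1+r)\alpha A+\beta B&\ge\chi V\qquad\text{if }k\ge1.\tag{III}
\end{align}
Open and shared edges have their turn directly after a pop without a forced push, so they need only~(I).
A boosted edge needs only (I) and the first triple.
For the latter, $\psi\alpha r+\theta\beta a\ge0.98g>\frac98rg$.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.1}
\begin{tabular}{ll|cc|c|c}
current edge & case & $A$ & $B$ & $V$ & $\alpha A+\beta B\ge$\\\hline
plain & & $1$ & $1$ & $1$ & $1$\\\hline
open, shared, & $\ell=0$, $m=1$ & $r$ & $a$ & $\le1$ & $1$\\
or boosted & $\ell=0$, $m\ge2$ & $h$ & $a^2$ & $\le1$ & $1.04$\\\hline
heavy & $m=1$ & $a$ & $a\beta$ & $r$ & $r$\\
 & $m=2$ & $1$ & $a^2\beta$ & $h$ & $0.8254$\\
 & $m\ge3$ & $ah$ & $a^3\beta$ & $h$ & $0.838$\\\hline
light & $\ell=0$, voucher kept & $h$ & $a(1+0.7\alpha)$ & $1$ & $1.17$\\
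 & $m=1$ & $a$ & $a\beta\chi$ & $1$ & $1$\\
 & $m=2$ & $1$ & $2a^2\beta$ & $1$ & $1.04$\\
 & $m\ge3$, $\ell=1$ & $ah$ & $2a^3\beta$ & $1$ & $1.05$\\
 & $m\ge3$, $\ell\ge2$ & $a^2h$ & $2a^3\beta g$ & $1$ & $1.03$\\\hline
shared & $m=1$ & $a$ & $1.5a\beta$ & $\psi$ & $\psi$\\
 & $m=2$ & $1$ & $1.5a^2\beta$ & $\psi$ & $\psi$\\
 & $m\ge3$, $\ell=1$ & $ah$ & $1.5a^3\beta$ & $\psi$ & $\psi$\\
 & $m\ge3$, $\ell\ge2$ & $a^2h$ & $1.5a^3\beta g$ & $\psi$ & $\psi$\\\hline
rich & $m=1$ & $a^2$ & $a\beta g$ & $0.91$ & $0.9105$\\
 & $m=2$ & $a$ & $a^2\beta g$ & $0.858$ & $0.8587$\\
 & $m\ge3$ & $a^2h$ & $a^3\beta g$ & $0.858$ & $0.862$\\\hline
favorable & $k\ge3$ & $a^3h$ & $a^2\beta g^2$ & $0.875$ & $0.878$\\
 & $k=2$, $\ell=1$ & $a$ & $a^2\beta$ & $0.875$ & $0.908$\\
 & $k=2$, $\ell=2$ & $a\tau$ & $a^2\beta g$ & $0.875$ & $0.8755$\\\hline
primed & $k=\ell=0$ & $1$ & $\eta$ & $\tau$ & $1.03$\\
 & $k\ge1$, any $\ell$ & $a$ & $\eta g$ & $\tau$ & $1.03$
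\end{tabular}
\caption{The cases of a turn. Rows that do not mention $\ell$ assume $\ell\ge1$, except for the first row.
The last column holds for all $\alpha\in[1/4,3/2]$.}\label{tab}
\end{table}

\medskip\noindent\emph{Turns: the cases.}
If $A\ge V$, then (I) implies (II).
If $rA\ge V$, then (I) implies (III).
For $\ell=0$, this settles heavy edges, rich edges, and light edges that lose their voucher: for them $A,B\ge V$, and $rA\ge V$ if $k\ge1$.
In all other cases we have $A\ge a^iA_0$ and $B\ge g^iB_0$ for a row $(A_0,B_0)$ of Table~\ref{tab} and an integer $i\ge0$.
We can take $i=0$ in the rows with $A_0<V$.

It is enough to check the rows themselves.
Indeed, let $A_0\ge V$, and suppose that one of (I)--(III) holds for the row.
Let $\pi$ be the ratio of its first term to its right-hand side, truncated at $1$.
Then $\pi\ge\min(\alpha,1)$, and by convexity and~\eqref{eq:basic},
\[
\pi a^i+(1-\pi)g^i\ge(\pi a+(1-\pi)g)^i\ge1 .
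\]

The last column of the table gives (I).
To verify an entry, replace $g$ and $\chi$ by each term of their minima in turn; the resulting functions are convex in $\beta$.
In the last two rows, use $\eta\ge1.09$ for $\alpha\le0.77$ and $\eta\ge1.07$ otherwise.

Inequality (II) remains to be checked in three rows.
There, $(2A-V)\alpha+\beta B$ is at least $1.06$ for the first light row, $1.02$ for the fourth light row, and $1.029$ for the first primed row.

Inequality (III) remains to be checked in five rows.
In the first light row, $k\ge1$ gives $A\ge ah$, and $((1+r)ah-1)\alpha+\beta B\ge1.14$.
In the last three light rows, the left-hand side is at least $1.57>a^3$.
In the second primed row, it exceeds $\chi\tau$ by at least $0.005$.
\end{proof}

\begin{proposition}\label{prop:runs}
For every $0<\lambda<\sqrt{12}$ there are $H$ and $c>0$ such that, for every $Q$ or its mirror image,
\[
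\sum_{\text{runs}}2^{-\sigma}\lambda^{-N}\ge c\enspace.
\]
\end{proposition}
\begin{proof}
A run has at most $3N$ turns and offers of late pops, and its potential at the stop is $e^{O(H)}$.
By Lemmas~\ref{lem:start} and~\ref{lem:step}, the weights $W$ of the runs satisfy $\sum We^{O(H+N/H)}\ge r^f$.

The $N$ removed points are the $f-1$ inner vertices of the initial front, the points exposed before the stop, and the deleted points.
A point of the first two kinds is pushed once and, with at most $H$ exceptions, popped before the stop, possibly late.
These two moves contribute $\frac14(1+O(1/H))$, apart from the factor $1/2$ of a late pop.
An exposure contributes $a$, and a deletion contributes $a/4$.
Hence $W\le 2^{-\sigma}r^{f}(a/4)^Ne^{O(H+N/H)}$.
Since $4/a=\sqrt{12}$, the claim follows for large $H$.
\end{proof}

\subsection{Recovering a run from its triangulation}
The \emph{record} of an exposed vertex $z$ says whether it was exposed as a right child, a first child, or another left child.
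For a left child, it also contains the predecessor $y$ and the parent $s$ at that time.
These determine the deleted points, as the points of $Q$ inside the triangle $yzs$.
For a first child, the record further says whether $ys$ was flipped, and if so, whether by a voucher or because of a late pop.
We call $z$ \emph{crossed} if $ys$ had a left flip and the triangle $yzs$ contains no deleted points.
In this case $z$ is adjacent to the apex of $ys$.

The at most $H$ first children of the final pops are \emph{exceptional}.
Two runs are \emph{alike} if they have the same stack at the stop, the same triangulation $T$, and the same exceptional vertices with the same records.

We order the left neighbors of a vertex in $T$, and also its right neighbors, angularly from bottom to top.
An edge is \emph{ordinary} if it belongs to the initial front or is a new edge of a pop, whether or not it is flipped later.
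Edges created by late pops are not ordinary, and do not belong to $T$.

\begin{lemma}\label{lem:star}
Let $z$ be exposed with predecessor $y$ and parent $s$.
\begin{itemize}
\item[(i)] If $z$ is a right child, it has no right neighbor below $yz$.
If $z$ is a left child, its right neighbors below $yz$ are $s$ and at most one lower vertex.
That vertex is the last deleted point of the triangle $yzs$, or comes from a right flip of $ys$.
There is at least one right neighbor above $yz$.
Each of these remained after the pop, or is a deleted left child of $s$.
\item[(ii)] If $z$ is a non-exceptional first child and $pz$ is the next ordinary edge ending in $z$ after $yz$, then $s$ is below $pz$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is read off the construction of $T$.
Note that a deleted child with anchor $z$ was above the line through $z$ and its predecessor, and that the slope of this line can only decrease with time.
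In~(ii), $y$ is popped while $z$ is current, so $ys$ was idle.
By Lemma~\ref{lem:idle}, the new front neighbor $p$ of $z$ is below~$zs$.
\end{proof}

A crossed vertex could be mistaken for a vertex that was exposed earlier.
The next lemma rules this out, and is the reason for (E2).

\begin{lemma}\label{lem:cross}
Consider two runs that are alike.
No vertex $z$ is crossed in the first run, with apex $c$ and parent $s$, while being a left child of $s$ with predecessor $c$ in the second.
\end{lemma}
\begin{proof}
Take the rightmost such $z$.
By the second run, all right neighbors of $z$ higher than $s$ are above $cz$.
In the first run, the point $z^+$ in the definition of the voucher is below $cz$, so it is not adjacent to $z$.
Hence $z^+$ was not deleted, and $zz^+$ was a new edge with apex $s$ that was flipped later.
Thus $T$ contains triangles $zsz'$ and $z'sz^+$, where $z<z'<z^+$ and $z^+$ is below $zz'$.

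Consider the role of $z'$ in the second run.
If it were joined to $s$ by a flip of the new edge starting at $z$, that edge would be $zz^+$, and $z^+$ would be above $cz$.
If $z'$ were a child of $s$, deleted or not, then the next neighbor $z^+$ of $s$ would be above $zz'$.
So $z'$ was the right neighbor of $s$ on the front when $s$ was popped.
In particular $s<z'$.
The triangle $sz'z^+$ lies under $z'$, and $sz'$ is ordinary.
Hence $z'$ is a left child with predecessor $s$ in the second run, and has at least two right neighbors.

In the first run, $zz^+$ had a left flip.
If $z'$ had been deleted, $z^+$ would be its only right neighbor.
So $z'$ is crossed, with apex $s$ and parent $z^+$.
It is not exceptional, and $z^+$ is its only right neighbor below~$zz'$.

Let $s'$ be the parent of $z'$ in the second run.
By the choice of $z$ we have $s'\ne z^+$, so $s'$ is above $zz'$.
By Lemma~\ref{lem:star}(ii), $z'$ is not a first child in that run.
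Thus $z^+$ is the last deleted point of the triangle $sz's'$.
It follows that $s'$ is the second right neighbor of $z'$, that $z^+<s'$, and that $s'$ is below $sz^+$.

Return to the first run.
Since the second right neighbor of $z'$ is to the right of $z^+$, the edge $zz^+$ had $m=1$ when it was created.
So its voucher was one-shot.
By (E2), $z^+$ was not a right child of $s$, and hence $sz^+$ was a front edge when $s$ was popped.
By Lemma~\ref{lem:star}(i), $s'$ was a remaining point at that time.
So it is above $sz^+$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:decode}
If two distinct runs are alike, then some edge is flipped because of a late pop in one of them, and is a flipped shared edge in the other.
\end{lemma}
\begin{proof}
For a vertex $z$ that is not deleted, let $J(z)$ consist of the left endpoints of the ordinary edges ending in $z$.
Add the parent if $z$ is a right child, and the apex if $z$ is crossed.
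The set $J(z)$ is determined by $T$ and the records of the vertices to the left of $z$.
Namely, start from the left neighbors of $z$ in $T$.
Discard the deleted points, and those left children $p$ for which $z$ is below the line through $p$ and its predecessor.
Then restore the edges flipped by vouchers.
The same records determine whether $z$ is deleted.

If all records agree, then the runs are equal.
Indeed, the records decide all offers and flips, and $J(x)$ decides how often we pop while $x$ is current.
So let $z$ be the leftmost vertex with different records.
The list $J(z)=(p_1,p_2,\dots)$, from bottom to top, is the same in both runs.
We claim that it almost determines the record.
\begin{itemize}
\item The vertex $z$ is a non-first left child if and only if $p_1$ is a left child whose parent is the highest right neighbor of $z$ below $p_1z$.
Indeed, in all other cases that neighbor, if it exists, outlives the parent of~$p_1$.
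\item Otherwise, $z$ is a right child if and only if $p_2$ exists and all right neighbors of $z$ are above $p_2z$.
This follows from Lemma~\ref{lem:star}.
\end{itemize}
Hence $z$ is a first child in both runs.
Suppose that it is crossed in the first run only.
Then its parent there is its only right neighbor below $p_2z$.
By Lemma~\ref{lem:star}(ii), this is also its parent in the second run, where its predecessor is $p_1$.
This contradicts Lemma~\ref{lem:cross}.
So the predecessor $y$ is the same in both runs.
The parent $x$ is then the same by Lemma~\ref{lem:star}(i), and $yx$ was flipped if and only if it is not in $T$.

Thus $yx$ is flipped because of the late pop of some vertex $s$ in one run, say the first, and by a voucher in the second.
The apex is $s$ in both, and $y<s<x$.
By its record, $y$ is not a left child of $s$.
So in the second run $ys$ was the top edge, with $m=0$, when $s$ was popped.
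It remains to show that $ys$ had positive depth when $s$ was pushed in the second run, as it had in the first.
Then it was waiting, and $yx$ is shared.

The last ordinary edge ending in $y$ is the same in both runs.
By the records, so is the set of points removed by offers while $y$ is the top, together with their anchors.
It suffices to show that the same ones among them are removed before $s$ is pushed, since then $y$ has the same geodesic at that push.
Suppose not, and let $d$ be the earliest such point that is removed before the push in one run but not in the other.
The line of its offer passes above $y$, and below $s$ and all points over the segment $ys$.
So, when $s$ is pushed in the other run, no point to the right of $y$ is below this line.
The points removed before $d$ are gone there too, and $d$ is neither marked nor the end of a spent edge, since it is removed later.
Hence the offer for $d$ exists at that push, contradicting Lemma~\ref{lem:push}.
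\end{proof}

\begin{proposition}\label{prop:mult}
Let $T^*$ be a triangulation of $Q$.
The sum of $2^{-\sigma}$ over all runs whose triangulation is contained in $T^*$ is at most $|Q|^{O(H)}$.
\end{proposition}
\begin{proof}
There are $|Q|^{O(H)}$ choices for the stack $s_0,\dots,s_j$ at the stop and for the exceptional vertices with their records.
The stack determines the front at the stop.
The removed points are $s_1,\dots,s_j$, the points under that front, and the points vertically under an edge of $T^*$ incident to one of $s_1,\dots,s_j$.
So the choice determines $T$, and all runs with this choice are alike.

Color each segment spanned by $Q$ red or blue, independently and uniformly.
With probability $2^{-\sigma}$, all edges created by the late pops of a given run are red and all its flipped shared edges are blue.
By Lemma~\ref{lem:decode}, these events are disjoint for distinct runs that are alike.
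\end{proof}

\section{A lower bound using a large convex polygon}\label{sec:bound}
A run may stop early if the front becomes short.
We therefore apply the process to a part of the point set whose front stays long for a linear number of steps.
The following lemma is a form of the positive-fraction Erd\H{o}s--Szekeres theorem~\cite{BV}, with its usual averaging proof (see, e.g.,~\cite{PV}).

\begin{lemma}\label{lem:es}
For every $K$ there is $\delta>0$ with the following property.
Let $P$ be a sufficiently large set of $n$ points in general position with distinct abscissae.
Possibly after a reflection, there are an intersection $Q$ of $P$ with $2K$ open half-planes and $K$ lines such that each line has at least $\delta n$ points of $Q$ below it, and no point of $Q$ is below two of the lines.
\end{lemma}
\begin{proof}
By the Erd\H{o}s--Szekeres theorem~\cite{ES}, there is $M=M(K)$ such that any $M$ points of $P$ contain a convex $6K$-gon.
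So $P$ spans $\Omega(n^{6K})$ of them.
Removing every third vertex gives a convex $4K$-gon in which every second side is distinguished.
Some such polygon arises at least $\delta n^{2K}$ times.
For each of its $2K$ distinguished sides, at least $\delta n$ points then lie beyond this side and beyond no other.

Let $Q$ consist of the points strictly on the inner side of all undistinguished sides.
The sides beyond which a point lies are consecutive, so a point of $Q$ lies beyond at most one side.
At least $K$ distinguished sides belong to the lower hull of the polygon, or at least $K$ belong to its upper hull.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Every set of $n$ points in general position in the plane has at least $(\sqrt{12}-o(1))^n$ triangulations.
Consequently, $\lim_{n\to\infty}t(n)^{1/n}=\sqrt{12}$.
\end{theorem}
\begin{proof}
Put $t(0)=t(1)=t(2)=1$.
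The function $t$ is nondecreasing, as one sees by removing a hull vertex.
So the double circle gives $\limsup t(n)^{1/n}\le\sqrt{12}$.
Let $\mu=\liminf t(n)^{1/n}$, and suppose that $\mu<\lambda<\sqrt{12}$.
Take $H$ from Proposition~\ref{prop:runs}, and take $\delta$ from Lemma~\ref{lem:es} with $K=H+3$.

Let $P$ be a large set with $t(n)$ triangulations, and let $Q$ be as in Lemma~\ref{lem:es}.
Mirror $P$ if Proposition~\ref{prop:runs} requires it.
At the stop of a run on $Q$, the front has at most $H+2$ vertices.
So one of the $K$ lines has no front vertex below it, and hence no remaining point.
Thus every run has $N\ge\delta n$.

The half-planes split $P\setminus Q$ into sets $P_1,\dots,P_{2K}$ whose convex hulls are disjoint from each other and from that of $Q$.
Choose a run, a triangulation of the $|Q|-N$ points that it leaves, and a triangulation of each $P_i$.
Together they extend to a triangulation of $P$.
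Proposition~\ref{prop:mult} therefore gives
\[
t(n)\ge n^{-O(H)}\sum_{\text{runs}}2^{-\sigma}\,t(|Q|-N)\prod_{i=1}^{2K}t(|P_i|)\enspace.
\]
Fix $0<\gamma<\mu$.
There is $c_\gamma>0$ with $t(i)\ge c_\gamma\gamma^i$ for all $i$.
By Proposition~\ref{prop:runs},
\[
t(n)\ge n^{-O(H)}c_\gamma^{2K+1}\gamma^n\sum_{\text{runs}}2^{-\sigma}\gamma^{-N}\ge c\,n^{-O(H)}c_\gamma^{2K+1}\gamma^n(\lambda/\gamma)^{\delta n}\enspace.
\]
Hence $\mu\ge\gamma(\lambda/\gamma)^\delta$.
Letting $\gamma$ tend to $\mu$ gives $\mu\ge\mu(\lambda/\mu)^\delta>\mu$, a contradiction.
\end{proof}

\section{Conclusions}
We showed that the double circle minimizes the number of triangulations up to a factor $2^{o(n)}$.
The proof also explains the constant: each edge of the initial hull can cost the factor that it costs in the double circle, while all losses at later edges are recovered.

Our argument gives no useful estimate of the subexponential factor, since it uses a bounded stack and the Erd\H{o}s--Szekeres theorem.
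It remains open whether $t(n)=\Theta(12^{n/2}n^{-3/2})$, and whether the double circle is an exact minimizer for every even~$n$.

\end{document}
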